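\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,booktabs}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\renewcommand{\arraystretch}{1.25}
\renewcommand{\phi}{\varphi}
\newcommand{\IP}{\mathbb P}\newcommand{\IC}{\mathbb C}\newcommand{\IF}{\mathbb F}
\newcommand{\ko}{\mathcal O}\newcommand{\ke}{\mathcal E}\newcommand{\kf}{\mathcal F}
\newcommand{\kk}{\mathcal K}\newcommand{\km}{\mathcal M}\newcommand{\kv}{\mathcal V}
\newcommand{\kz}{\mathcal Z}\newcommand{\ka}{\mathcal A}
\newcommand{\ty}[2]{\mathrm{#1}_{#2}}
\newcommand{\nm}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Sym}{Sym}

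\title{The degree of the period map for surfaces with $K^2=p_g=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the period map of minimal surfaces of general type with $K^2=p_g=1$, which Catanese proved in 1980 to have degree at least two, has degree $45\,745\,855\,920$.
\end{abstract}
\subjclass{14J29; 14C34, 14J27, 14N10}
\keywords{Torelli problem, surface of general type, elliptic K3 surface, theta-characteristic}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Recall that the Torelli problem asks to what extent a variety is determined by its polarised Hodge structure. The classical test case in general type is that of minimal surfaces $X$ with $K_X^2=p_g(X)=1$. Their moduli space $\mathfrak M$ is irreducible of dimension $18$, and $K_X^\perp\subset H^2(X,\mathbb Z)$ is even unimodular of signature $(2,18)$. So the period map
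\[\mathcal P\colon\mathfrak M\longrightarrow\mathfrak F\]
takes values in a space of the same dimension, namely the space of isomorphism classes of Hodge structures of K3 type on this lattice. This is also the moduli space of elliptic K3 surfaces with a section. We determine the degree of $\mathcal P$.

\begin{rem}
Our starting point is the canonical curve of $X$. For general $X$ it is a curve of genus two on which $K_X$ restricts to a theta-characteristic without sections. Its half-canonical ring is therefore of type $A(0)$ in the classification of Coughlan, Franciosi, Pardini and Rollenske \cite{CFPR}, with relations $z_1^2=f_6$ and $z_2^2=g_6$. On $X$ these two relations become a pencil of conics, and we study $X$ through the determinant of this pencil.
\end{rem}

These surfaces entered Hodge theory with Kynev's counterexample to infinitesimal Torelli \cite{Ky}. Catanese \cite{Ca79} and Todorov \cite{To} described all of them, and Catanese \cite{Ca80} proved that $\mathcal P$ is generically finite of degree at least two, so that even generic Torelli fails. To our knowledge this bound has not been improved; it is the one quoted in the recent paper \cite{DLM}. Associated K3 surfaces are classical on the $12$-dimensional locus where the bicanonical map is Galois \cite{To,Mo}.

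The closest result we know concerns elliptic surfaces with $p_g=q=1$. Engel, Greer and Ward \cite{EGW} showed that their period map is dominant of degree greater than one, and the degree is found to be $121\,576$ in \cite{EE}. There, as here, one reaches a K3 surface by taking a Jacobian and a quadratic twist.

In Section \ref{s:K3} we give an algebraic formula for $\mathcal P$. It places the fibre over a K3 surface $S$ inside a projective surface $\Sigma$, which parametrises $3$-Selmer classes of the quadratic twists of $S$ at two points. In Sections \ref{s:selmer} and \ref{s:chern} we construct a degeneracy scheme in $\Sigma$ containing the fibre and compute its class. The scheme has further points. Some come from rational bisections of $S$, which we count in Section \ref{s:bisections} using the theta-characteristics of a curve of genus ten, and the others lie on the boundary. The complete list is in Theorem \ref{thm:Z}, and it gives the following.

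\begin{main}
The period map of minimal surfaces of general type with $K^2=p_g=1$ has degree
\[45\,745\,855\,920 .\]
That is, a very general point of $\mathfrak F$ is the period point of exactly this number of pairwise non-isomorphic surfaces.
\end{main}

\section{Notation and preliminary results}

\subsection{Set-up}\label{ss:setup}
We work over $\IC$ and put $\zeta=e^{2\pi i/3}$. Let $\ka=H^0(\ko_{\IP^1}(8))\oplus H^0(\ko_{\IP^1}(12))$, a space of dimension $22$. We fix a very general $(A,B)\in\ka$ and the elliptic K3 surface
\[S\colon y^2=x^3+A(t)x+B(t).\]
It has nodal fibres over $24$ points $t_i$, which we call the \emph{cusps}. Its Mordell--Weil group is trivial, and no non-trivial automorphism of $\IP^1$ lifts to $S$. The monodromy on its $3$-torsion is $SL_2(\IF_3)$, and is generated by the loops around any $22$ cusps.

For $p,q\in\IP^1$ we write $d=(t-p)(t-q)$, and we denote by $S_{p,q}$ the twist $dy^2=x^3+Ax+B$. If $p\ne q$ are not cusps, then $S_{p,q}$ has $\chi(\ko)=3$ and two fibres of type $I_0^*$.

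\medskip\noindent\textbf{Convention.} Families of objects attached to $S$ are considered over all of $\ka$. Since $S$ is very general, a family of dimension less than $22$ has no member on $S$, and an irreducible family of dimension $22$ has only finitely many, all of them general.

\subsection{Degeneracy loci}
Let $\mathcal B_0\to\mathcal B_1$ be a map of vector bundles of ranks $r$ and $r+1$ on a smooth compact surface or orbifold. If the scheme defined by its maximal minors is finite, then its length is $c_2(\mathcal B_1-\mathcal B_0)$ by the Thom--Porteous formula \cite[14.4]{Fu}. This number does not change under a twist by a line bundle.

\begin{lem}\label{lem:weights}
Give the variables of $\IC\{x,y\}$ positive integral weights $w,w'$. Let $M$ be an $(r+1)\times r$ matrix whose entry $(i,j)$ has weighted order at least $\alpha_i+\beta_j$, and let $\nu$ be the coefficient of $z^2$ in $\prod(1+\alpha_iz)/\prod(1-\beta_jz)$.
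\begin{enumerate}
\item If the terms of weight $\alpha_i+\beta_j$ form a matrix of rank $r$ outside the origin, then $M$ has length $\nu/ww'$.
\item Let $w=w'=1$. Blow up the origin and divide entry $(i,j)$ by $\alpha_i+\beta_j$ times the exceptional curve. If the new matrix has finite length $\nu'$, then $M$ has length $\nu+\nu'$.
\end{enumerate}
\end{lem}
\begin{proof}
In (ii) we may change $M$ by terms of high order and extend it to a projective surface. The new matrix is a map $\bigoplus\ko(\beta_jE)\to\bigoplus\ko(-\alpha_iE)$ near the exceptional curve $E$, so $c_2$ changes by $\nu E^2=-\nu$. For (i), substitute $x^w,y^{w'}$ for $x,y$ and apply (ii).
\end{proof}

\subsection{The Hesse pencil}
We collect some facts on the cubics
\[\mu_0(\theta_0^3+\theta_1^3+\theta_2^3)-3\mu_1\theta_0\theta_1\theta_2,\qquad\kappa=\mu_0/\mu_1,\]
see \cite{AD}. The projectivities preserving the pencil act on the nine flexes as $G=\IF_3^2\rtimes SL_2(\IF_3)$. The preimage of the translations in $SL_3(\IC)$ is the Heisenberg group. It acts irreducibly, and its non-scalar elements have trace zero.

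The involution of $G$ fixing a flex $o$ lifts to a reflection $r_o$ of order two. The monodromy around the triangle $\kappa=0$ has three lifts to $G$ that fix a flex. They are represented by the reflections multiplying one coordinate by $\zeta^{-1}$, and each fixes the three flexes on one side of the triangle.

The tangent at the flex $(0:1:-1)$ is $\tilde m=\mu_1\theta_0+\mu_0(\theta_1+\theta_2)$. The cubic is the sum of $\frac34\tilde m(\theta_1-\theta_2)^2$ and a binary cubic in $(\theta_0,\theta_1+\theta_2)$, whose value at $(-\mu_0,\mu_1)$ is $\delta=\mu_0(\mu_1^3-\mu_0^3)$. So, up to constants, a Weierstrass basis with the same Aronhold invariants consists of $\tilde m/\delta$, a binary form with value $1$ at $(-\mu_0,\mu_1)$, and $\theta_1-\theta_2$. After twisting by $d$, the Weierstrass coordinates of a linear form $\kappa^{-1}g\,\theta_0+\sigma_1\theta_1+\sigma_2\theta_2$ are therefore
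\begin{equation}\label{eq:weier}
\xi_1=\mu_1^3(1-\kappa^3)g+(\ast)\xi_2,\qquad\xi_2=\mu_1(\sigma_1+\sigma_2-2g),\qquad\xi_3=\sqrt d\,(\sigma_1-\sigma_2),
\end{equation}
where $(\ast)$ is regular at $\kappa=0$.

\section{Surfaces with $K^2=p_g=1$ and families of plane cubics}\label{s:K3}

By \cite[\S1]{Ca80} the canonical model of $X$ is defined in $\IP(1,2,2,3,3)$ by
\[F=z_1^2+2x_0l_1z_2+f,\qquad F'=z_2^2+2x_0l_2z_1+f',\]
where the $l_i$ are linear and $f,f'$ are cubic forms in $y_0=x_0^2,y_1,y_2$. These equations are unique up to linear changes of the $y_i$ preserving $\langle y_0\rangle$, and up to rescaling or exchanging the $z_i$. For general $X$ we may take $l_i=y_i$.

The fibres of the bicanonical map $X\to\IP^2$ are the base loci of the pencils of conics $F+tF'$, whose determinant is
\begin{equation}\label{eq:phi}
\phi=-y_0l_1^2+tf+t^2f'-t^3y_0l_2^2 .
\end{equation}
Conversely, a general $\phi\in\Sym^3\IC^3\otimes H^0(\ko_{\IP^1}(3))$ with $\phi(p)=m\ell_p^2$ and $\phi(q)=m\ell_q^2$, for one and the same linear form $m$, can be written as in \eqref{eq:phi}. The choices involved are the changes of coordinates just listed. So $\mathfrak M$ is birational to the moduli space of such data $(\{p,q\},\phi)$.

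Replacing $\ell_p$ by $\sqrt{t-p}\,\ell_p$ makes $\phi$ divisible by $t-p$. Hence the Aronhold invariants of $\phi$, which have degrees $12$ and $18$, are of the form $(Ad^2,Bd^3)$ with $(A,B)\in\ka$. We denote the corresponding elliptic surface by $\Phi(X)$.

\begin{prop}\label{prop:period}
If $\Phi$ dominates $\mathfrak F$, then $\Phi=\mathcal P$.
\end{prop}
\begin{proof}
We let $(l_1,l_2,f,f')$ vary in a small Zariski open set. Let $P_X=K_X^\perp$, and let $P_S$ be the orthogonal complement of section and fibre in $H^2(\Phi(X),\mathbb Z)$.

We first imitate the trigonal construction of Recillas \cite{Re}. Let $\tilde Y$ be the surface of unordered pairs of points in a fibre of $X\to\IP^2$, with the involution given by the complementary pair. By the representation theory of $\mathfrak S_4$, the incidence correspondence identifies the $2$-forms on $X$ with the anti-invariant $2$-forms on a resolution of $\tilde Y$. A pair spans a component of a singular conic of the pencil, so $\tilde Y$ is the double cover $s^2=-t$ of $\{\phi=0\}$. A plane cubic maps onto its Jacobian, and the twist disappears on this cover. This gives a dominant map $\tilde Y\dashrightarrow\Phi(X)$, under which the involution becomes $-1$. We obtain a morphism of variations of Hodge structure $P_S\otimes\mathbb Q\to P_X\otimes\mathbb Q$ which is non-zero on $H^{2,0}$.

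By dominance, the very general $P_S\otimes\mathbb Q$ is simple with only scalar endomorphisms. So the morphism is a similitude. We scale it so that it maps $P_S$ into $P_X$, but not into $\ell P_X$ for any prime $\ell$.

The affine surface $\{x_0=1\}$ is the Milnor fibre of the cone over the canonical curve, and its second homology surjects onto $P_X$. Our family contains all deformations of the cone by terms of lower weight, in particular by constant and linear terms. So its discriminant is irreducible, with a node at the general point. By Picard--Lefschetz theory \cite[Ch.~7]{Lo}, the vanishing cycles generate $P_X$ and are conjugate up to sign. Since $P_X$ is unimodular, a non-zero monodromy invariant subspace of $P_X/\ell$ pairs non-trivially with a vanishing cycle. It then contains that cycle, and hence all of them. Thus $P_S\to P_X$ is onto. A bijective similitude of unimodular lattices of signature $(2,18)$ is an isometry.
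\end{proof}

From now on we count the fibre of $\Phi$ over $S$. It will turn out to be non-empty, so Proposition \ref{prop:period} applies.

\section{The Selmer surface}\label{s:selmer}

\subsection{Cubics and flat bundles}
As in the geometric form of $3$-descent \cite{dJ}, we allow the cubics to lie in a projective bundle. We also drop the condition that the two lines $m$ agree.

\begin{defin}
Let $\Sigma^\circ$ be the set of isomorphism classes of $(p,q,\ke,\phi)$, where $p\neq q$ are not cusps, $\ke$ is a bundle of rank $3$ and degree $0$ on $\IP^1$, and $\phi\in H^0(\Sym^3\ke\otimes\ko(3))$ is a cubic, taken up to scalar, with invariants $(Ad^2,Bd^3)$ and with $\phi(p)=m_p\ell_p^2$, $\phi(q)=m_q\ell_q^2$.
\end{defin}

Away from $p$, $q$ and the cusps, such a cubic is locally in Hesse form, uniquely up to $G$. Here $\mu_0,\mu_1$ are multivalued sections of $\ko(2)$, normalised so that the invariants are $(A,B)$. At a cusp we may assume $\mu_1\ne0$, and then $\kappa^3$ is a local coordinate. Up to a common factor, $\ke$ is generated by
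\begin{equation}\label{eq:lattice}
\kappa^{-1}\theta_0,\ \theta_1,\ \theta_2\ \text{ at a cusp,}\qquad\theta_0,\ \theta_1+\theta_2,\ \sqrt{t-p}\,(\theta_1-\theta_2)\ \text{ at }p,
\end{equation}
and $m_p=\tilde m$. Indeed, at a cusp this is the unique model with smooth total space and nodal fibre. At $p$, the substitution of Section \ref{s:K3} produces a smooth family on which the covering involution acts by a reflection.

So a section $\sum\sigma_j\theta_j$ of $\ke$ is a multivalued vector $(\sigma_j)$. Its monodromy is one of three reflections at each cusp, and some $r_{o_p}$, $r_{o_q}$ at $p$ and $q$. The product of these $26$ reflections is a scalar $\zeta^{-k}$. Conversely, any such tuple defines a cubic by \eqref{eq:lattice}. Multiplying the generators at $t_1$ by $\kappa^k$ gives a vector bundle of degree $\frac{24}3-\frac22-k$. Thus \emph{the points of $\Sigma^\circ$ over $(p,q)$ are the tuples with product $\zeta^{-1}$, up to conjugation by $\IF_3^2\rtimes\{\pm1\}$}. In particular $\Sigma^\circ$ is finite and \'etale over an open subset of $\IP^1\times\IP^1$.

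Let $\Sigma$ be the normalisation of $\IP^1\times\IP^1$ in $\Sigma^\circ$. The universal bundle $\ke$ has transition functions defined up to roots of unity, which affects neither rational Chern classes nor degeneracy loci. We write $\ke=\kv(-\frac73t_1)$, where $\kv$ is generated by \eqref{eq:lattice} in the flat frames $\theta_j$.

\subsection{The boundary}
A collision is of type I if $p$ or $q$ meets a cusp, of type II if $p$ meets $q$, and of type III if both meet the same cusp. Table \ref{tab:types} subdivides these types. There $L$ is the side fixed by the reflection at the cusp, and the product of the colliding reflections has eigenvalues $e^{2\pi i\rho_j}$. The eigenvalues distinguish $\ty{III}c$ from $\ty{III}d$.

We denote by $\Gamma_p$ the part of type $\ty Ib$ of the pull-back of $\sum\{p=t_i\}$ to $\Sigma$, and we define $\Gamma_q$ likewise. We denote by $\Lambda$ the part of type $\ty{II}b$ of the pull-back of the diagonal. We abbreviate
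\[\nm\alpha\beta=\tfrac12(3^{23}\alpha+3^{11}\beta).\]

\begin{table}[ht]
\caption{Types of collisions. The last column gives the degrees of the local equations of $\Gamma_p$ and $\Lambda$ when $t$ has degree one.}\label{tab:types}
\begin{tabular}{ccccc}\toprule
Type&flexes&exponents $\rho_j$&sheets&$\Gamma_p,\Lambda$\\\midrule
$\ty Ia$&$o_p\in L$&$0,\frac12,-\frac13$&$\nm{\frac13}{1}$\\
$\ty Ib$&$o_p\notin L$&$-\frac16,\frac13,0$&$\nm{\frac23}{-2}$\\
$\ty{II}a$&$o_p=o_q$&$0,1,0$&$\nm{\frac19}{-1}$\\
$\ty{II}b$&$o_p\ne o_q$&$\frac13,\frac23,0$&$\nm{\frac89}{0}$\\
$\ty{III}a$&equal, on $L$&$0,1,-\frac13$&$\nm{\frac1{27}}{-\frac13}$&$0,0$\\
$\ty{III}b$&distinct, on $L$&$\frac13,\frac23,-\frac13$&$\nm{\frac2{27}}{\frac43}$&$0,1$\\
$\ty{III}c$&on one side other than $L$&$\frac23,0,0$&$\nm{\frac4{27}}{-\frac43}$&$1,\frac12$\\
$\ty{III}d$&on one side other than $L$&$\frac13,\frac13,0$&$\nm{\frac2{27}}{-\frac23}$&$1,1$\\
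$\ty{III}e$&on different sides&$-\frac19,\frac29,\frac59$&$\nm{\frac23}{0}$&$\frac23,1$\\\bottomrule
\end{tabular}
\end{table}

\begin{lem}\label{lem:sheets}
The cover $\Sigma\to\IP^1\times\IP^1$ has $\nm1{-1}$ sheets. Near a given collision, the number of sheets of each type is as in Table \ref{tab:types}. Near a point $(t_i,t_j)$ with $i\ne j$, there are $\nm{\frac49}{-\frac83}$ sheets on which both collisions have type $\ty Ib$.
\end{lem}
\begin{proof}
Let $\alpha$ be the proportion of all $3^{28}$ tuples that have the given type; it is read off from the second and third columns. The product of a tuple lies in the Heisenberg group. Varying the reflections at the other cusps, we see that it is scalar for $3^{26}\alpha$ tuples of the given type.

The sum of these scalars is the sum of $\chi=\frac13\tr$ over all tuples of the type. By Schur's lemma, $\chi$ is multiplicative on sums that are invariant under conjugation by the Heisenberg group. The nine $r_o$ add up to $3$, the three reflections at a cusp add up to $2+\zeta^{-1}$, and $(2+\zeta^{-1})^{24}=3^{12}$. So the sum is $3^{14}z$, where $z$ is $\alpha$ multiplied by a factor $\chi(\prod g)/\prod\chi(g)$ for each cluster of colliding reflections $g$.

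Hence $3^{25}\alpha+3^{13}\beta$ tuples have product $\zeta^{-1}$, where $\beta=2\operatorname{Re}(\zeta z)$. The exponents give the listed values of $\beta$. Finally, the group of order $18$ acts freely on these tuples, because reflections fixing a common flex have a common eigenvector with eigenvalues $\pm1$, and so have product $1$.
\end{proof}

Colliding reflections are monomial in a suitable Hesse frame. So $\sigma_0,\sigma_1,\sigma_2$ are the values of one multivalued function $\sigma$ on a triple cover of a disc, simply branched over the points $p,q$ in the disc. This function is regular, except for an exponent $-\frac13$ at one point over the cusp. The line $m_p$ is characterised by two conditions: $d\sigma=0$ at the ramification point, and $\sigma_1=\kappa\sigma_0$, where $\sigma_0$ is the value on the unramified sheet.

We use the coordinate $t=\kappa^3$. In type I the cover is the union of $w^2=p-t$ and a disc. In types $\ty{III}a$--$\ty{III}d$ it is the union of a disc and the annulus
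\[uv=\tfrac1{16}(p-q)^2,\qquad t=\tfrac12(p+q)+u+v .\]
Table \ref{tab:models} gives a frame $\epsilon_1,\epsilon_2,\epsilon_3$ of $\kv$ and the lines $m_p,m_q$ in this frame. The function $\epsilon_3$ lives on the disc, and the branches are chosen so that $\epsilon_2/\epsilon_1$ is rational. Types $\ty{II}a$ and $\ty{II}b$ are given by the rows $\ty{III}a$ and $\ty{III}b$, with $t^{-1/3}$ replaced by the unit $\kappa^{-1}$.

\begin{table}[ht]
\caption{Local models}\label{tab:models}
\small
\begin{tabular}{cccccc}\toprule
Type&$p,q$&$\epsilon_1,\epsilon_2$&$\epsilon_3$&$m_p,m_q$&$\lambda$\\\midrule
$\ty Ia$&$p$&$1,\ w$&$t^{-1/3}$&$(1,0,1)$\\
$\ty Ib$&$p=x^2$&$(x+w)^{-1/3}\cdot(1,w)$&$1$&$(3x,1,3)$\\
$\ty{III}a$&$p,q$&$1,\ u-v$&$t^{-1/3}$&$(1,0,1)$&$1$\\
$\ty{III}b$&$y\pm2x^3$&$u^{1/3},\ v^{2/3}$&$t^{-1/3}$&$(\pm2x,1,3x^2)$&$x$\\
$\ty{III}c$&$(x^3\pm y)^2$&$(u+x^6)^{-1/3}\cdot(u,x^2)$&$1$&$(1,3x^4\pm2xy,3x^2)$&$x$\\
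$\ty{III}d$&$(x^3\pm y^3)^2$&$\bigl(\frac{u^2}{u+x^6}\bigr)^{1/3},\ \bigl(\frac{v^2}{v+y^6}\bigr)^{1/3}$&$1$&$(x^4\pm2xy^3,y^4\pm2x^3y,3x^2y^2)$&$xy$\\\bottomrule
\end{tabular}
\end{table}

In type $\ty{III}e$ the cover is $t=w^3-\frac32(x+y)w^2+3xyw$, so $p=\frac12x^2(3y-x)$. The frame is $w^{-1/3}(1,w,w^2)$, we put $\lambda=x-y$, and
\[m_p=w^{-1/3}\Bigl(\bigl(1-\tfrac{x+y}2\bigr)(w-x)^2+\tfrac34(x-y)^2(w+2x)\Bigr).\]
Exchanging $x$ and $y$ gives $q$ and $m_q$.

All these frames are quasi-homogeneous, with $\epsilon_j$ of degree $\rho_j$. Near the boundary circle of the disc they are holomorphic in the parameters. They stay independent at the origin, where $\epsilon_j$ becomes $t^{\rho_j}$ times a flat vector. So we can glue them to the flat bundle outside the disc.

The parameter spaces have the same ramification over $\IP^1\times\IP^1$ as $\Sigma$, namely index $2$ in type $\ty Ib$, index $3$ in type $\ty{II}b$ and index $1$ otherwise. So they are orbifold charts of $\Sigma$, and $\ke$ extends to a vector bundle on $\Sigma\times\IP^1$. The cubic $\phi$ extends by Hartogs' theorem, and its invariants are $(Ad^2,Bd^3)$ everywhere.

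\subsection{The degeneracy scheme}
The vectors $m_p,m_q$ generate line bundles $\km_p,\km_q$ on $\Sigma$. In all the models, $\lambda^3$ is an equation of $\Lambda$ and
\[m'=\lambda^2(m_p-m_q)/(p-q)\]
is regular. Moreover $m_p$ and $m'$ are independent along $\Lambda$, except at the points of type $\ty{III}d$.

Let $\kk\subset\ke/d\ke$ be the saturated subsheaf of the elements with values in $m_p$ at $p$ and in $m_q$ at $q$. Near the diagonal it is freely generated by
\begin{equation}\label{eq:K}
(t-q)m_p\qquad\text{and}\qquad\lambda^2m_p+(t-p)m'.
\end{equation}
It is a subbundle outside the points of type $\ty{III}d$. There we denote its preimage in $\ke$ by $\kf$, so $\chi(\kf)=-1$ on each fibre of $\pi\colon\Sigma\times\IP^1\to\Sigma$.

\begin{defin}
Let $\kz\subset\Sigma$ be the degeneracy scheme of the complex $R\pi_*\ke\oplus\kk\to\ke/d\ke$, represented by a map of bundles of ranks $r$ and $r+1$. Outside type $\ty{III}d$ its points are those where $H^0(\kf)\ne0$.
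\end{defin}

If $p\ne q$ and $\ke$ is trivial, this condition means $m_p=m_q$, which is the situation of Section \ref{s:K3}.

\section{Chern classes}\label{s:chern}

Let $h,h_p,h_q$ be the classes of a point on the lines with coordinates $t,p,q$. We put $H=h_p+h_q$ and $\Gamma=\Gamma_p+\Gamma_q$.

\begin{lem}\label{lem:int}
We have $h_p\Gamma_p=0$ and
\begin{gather*}
h_ph_q=\nm1{-1},\quad h_q\Gamma_p=\nm{16}{-48},\quad h_p\Lambda=\nm{\tfrac89}0,\quad\Lambda^2=\nm{\tfrac89}8,\\
\Gamma_p^2=\nm{-\tfrac{32}9}0,\quad\Gamma_p\Lambda=\nm{\tfrac{128}9}{-32},\quad\Gamma_p\Gamma_q=\nm{\tfrac{2320}9}{-1520}.
\end{gather*}
Moreover $c_1(\km_p)=M_p:=\frac{11}3h_p-\frac13\Gamma_p-\frac23\Lambda$, and the Chern roots of $\kk$ are $M_p-H$ and $M_q-\frac23\Lambda$.
\end{lem}
\begin{proof}
Products with $h_p$ or $h_q$ count sheets. At the points of a type III, two divisors without common components and with equations of degrees $w,w'$ meet with total multiplicity $ww'$ times the number of sheets. Now use Table \ref{tab:types}, together with $\Gamma_p^2=-\Gamma_p(24h_p-\Gamma_p)$ and $\Lambda^2=H\Lambda-\Lambda(H-\Lambda)$. For $\Gamma_p\Gamma_q$ add $24\cdot23\,\nm{\frac49}{-\frac83}$.

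The vector $\tilde m$ is a section of $\km_p((2+\frac73)h_p)$, defined up to roots of unity and invertible on $\Sigma^\circ$. Comparing the values on the unramified sheet in Table \ref{tab:models} shows that its divisor is $\frac13(24h_p-\Gamma_p)-\frac23\Lambda$. This gives $M_p$. Finally, by \eqref{eq:K}, evaluation at $q$ maps $\kk$ onto $\km_q(-\frac23\Lambda)$ with kernel $\km_p(-H)$.
\end{proof}

The next computation is in the spirit of Chiodo's formula for twisted curves \cite{Ch}.

\begin{lem}\label{lem:ch}
We have $c_1(\kv)=7h-\frac12H$, $\ch_3(\kv)=\nm{\frac{647}{2916}}{-\frac{133}{108}}$ and
\[\ch_2(\kv)=h\bigl(\tfrac12H-\tfrac19\Gamma-\tfrac29\Lambda\bigr)+\gamma,\qquad\gamma=\tfrac18H^2-\tfrac19H\Lambda=\nm{\tfrac{17}{324}}{-\tfrac14}.\]
\end{lem}
\begin{proof}
We modify $\kv$ in three steps, along centres $Z$ of codimension $r=3,2,1$ pulled back from $(\IP^1)^3$. First we blow up the points $t=p=q=t_i$. Then we blow up the strict transforms of the curves $t=p=t_i$, $t=q=t_i$ and $t=p=q$. The last centres are the strict transforms of the divisors $t=p$, $t=q$ and $t=t_i$. We split each centre according to type, and we pass to finite covers to make fractional multiples of divisors Cartier.

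In each step the normal bundle of $Z$ has the form $T^{\oplus r}$. Locally along $Z$, the current bundle has a frame $\epsilon_j$ that is homogeneous of degrees $\rho_j$ in the normal directions. The local models show this, and by homogeneity it remains true on the exceptional divisors of the earlier steps. Let $D$ be the exceptional divisor, with $D=Z$ if $r=1$. Dividing $\epsilon_j$ by the $\rho_j$-th power of an equation of $D$ gives the next bundle, which is flat at the general point of $D$.

Where the points have collided at $t_0$, the section $\epsilon_j$ is $(t-t_0)^{\rho_j}$ times a flat vector. So the corresponding Chern root on $Z$ is $-\rho_jT$, and the modification replaces it by $-\rho_j(T-D)$. Now $T-D$ restricts to the hyperplane class on $D=Z\times\IP^{r-1}$. Hence $T^k-(T-D)^k$ pushes forward to $T^{k-r}[Z]$ if $k\ge r$, and to zero otherwise. After the last step the bundle is flat, so
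\[k!\,\ch_k(\kv)=(-1)^k\sum_{Z,\ r\le k}\Bigl(\sum_j\rho_j^k\Bigr)T^{k-r}[Z].\]

For $k=1$ this is the claim. For $k=2$ it reads $2\ch_2=\frac14(2h+H)^2-\frac29\Gamma h-\frac49\Lambda(h+h_p)$. For $k=3$ we need the degrees of $T$ per sheet. They are $T^2=22$ on $t=p$ and $T^2=1$ on $t=t_i$, and $\deg T=-1$, respectively $-22$, on the curves of type I, respectively II. The divisors and the types I, II, III then contribute, in this order,
\[6\ch_3=\nm{-\tfrac{83}{18}}{\tfrac{83}{18}}+\nm{\tfrac{22}9}{\tfrac{10}9}+\nm{\tfrac{242}{27}}{-22}+\nm{-\tfrac{1328}{243}}{\tfrac{80}9}.\qedhere\]
\end{proof}

\begin{prop}\label{prop:class}
If $\kz$ is finite, then its length is $168\,680\,449\,404$.
\end{prop}
\begin{proof}
We need $c_2(\mathcal N)$ for $\mathcal N=(-R\pi_*(d\ke)-\kk)\otimes\ko(H)$. By Grothendieck--Riemann--Roch,
\[\ch\mathcal N=-\pi_*\bigl(\ch(\kv)(1-\tfrac{10}3h)\bigr)-e^{M_p}-e^{M'},\qquad M'=M_q+H-\tfrac23\Lambda .\]
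Thus $c_1=-\frac{41}6H+\frac49\Gamma+\frac{20}9\Lambda$ and $c_2=\frac12(c_1^2+M_p^2+M'^2)+\ch_3(\kv)-\frac{10}3\gamma$. Lemma \ref{lem:int} gives
\[c_1^2=\nm{\tfrac{8801}{1458}}{-\tfrac{10675}{54}},\qquad M_p^2=\nm{\tfrac{160}{81}}{-\tfrac{32}3},\qquad M'^2=\nm{-\tfrac{76}{81}}{\tfrac{76}9}.\]
So $c_2=\nm{\frac{5225}{1458}}{-\frac{5419}{54}}=\frac14(5225\cdot3^{17}-5419\cdot3^8)$.
\end{proof}

\section{Rational bisections and spin curves of genus ten}\label{s:bisections}

Let $p\ne q$ not be cusps. A section $P$ of $S_{p,q}$ has height $6+2P\cdot O-j$, where $j$ is the number of fibres $I_0^*$ in which $P$ misses the identity component \cite{Sh}. Let $N_{14},N_8,N_5$ be the numbers of pairs $(\{p,q\},\pm P)$ for which $(\text{height},j)$ equals $(14,0)$, $(8,0)$, $(5,1)$ respectively.

\begin{prop}\label{prop:N}
We have $N_{14}=523\,776\cdot11\,178$, $N_8=524\,799\cdot24$ and $N_5=394\,656$. For each of these sections, the induced map from the rational curve $s^2=d$ to $S$ is an immersion.
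\end{prop}

Write $x(P)=a/c$ with $a,c$ coprime and $\deg a=\deg c+4$. If $j=0$, then $c=dl^2$ with $\deg l=P\cdot O$. For height $5$ we may assume $c=t-q$. Let $\varpi\colon C\to\IP^1$ be the trigonal curve $x^3+Ax+B=0$. It has genus $10$ and $K_C=\ko_C(6)$. The curve $a=cx$ meets each fibre once. So $a/c$ defines a section exactly when $a-cx$ cuts out on $C$ an even divisor (for $j=0$), or an even divisor plus one point (for height $5$).

\subsection{Heights $8$ and $14$}
We use the relation between theta-characteristics and double covers of ruled surfaces, for which see \cite{vG}. We have $a-cx=\beta^2$ with $\beta\in H^0(\vartheta(k))$, where $\vartheta$ is a theta-characteristic and $k=\deg l$ is $1$ or $4$.

By duality, the coefficient of $x^2$ in a product defines a non-degenerate quadratic form on $\varpi_*\vartheta(1)$. So this bundle is $\ko(n)\oplus\ko\oplus\ko(-n)$ with $n=h^0(\vartheta)$, and its isotropic lines form a surface $\IF_n$. Multiplication by $x$ is self-adjoint and traceless. Giving it is the same as giving the equation $\langle\beta,x\beta\rangle$ of a curve $R\in|-2K_{\IF_n}|$.

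For $n=0,1,2,3$ such data form an irreducible family of dimension $25-3$, $25-3$, $25-4$, $26-5$ respectively. If $n\geq4$, then $\vartheta=\ko_C(3)$ and $n=4$. So $n=0$ for $2^9(2^{10}+1)-1=524\,799$ theta-characteristics and $n=1$ for $2^9(2^{10}-1)=523\,776$, and in these cases $R$ is very general.

A nowhere vanishing isotropic $\beta$ is a section of $\IF_n$ on which $R$ cuts out the divisor of $c$. It has self-intersection $k-1$. Hence $n=0$ if $k=1$, and $n=1$ if $k=4$. We have to count the sections on which $R$ cuts out a divisor of the form $dl^2$. The pairs formed by $R$ and such a section make up an irreducible family of dimension $22$. So $dl$ has simple zeros, none of which is a cusp. This gives the statement on immersions. It also shows that $a$ and $c$ are coprime, since $\beta^2$ cannot vanish on a reduced fibre of $\varpi$.

For $k=1$, a general curve of bidegree $(4,4)$ is tangent to $24$ lines of a ruling.

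For $k=4$, consider the K3 double cover of $\IF_1$ branched over $R$. Let $E$ and $F$ be the preimages of the negative section and of a fibre. We need the number $\nu_2$, where $\nu_i$ is the number of irreducible rational curves in $|E+iF|$. By the genericity just used, for $i\le2$ these curves are immersed and meet the $24$ nodal fibres transversally, in $48$ points.

By \cite[Thm.~1.1]{BL}, the reduced genus zero Gromov--Witten invariant of a primitive class of square $2g-2$ is the coefficient of $z^g$ in $\prod(1-z^n)^{-24}$. For $E+F$ and $E+2F$ this gives $324$ and $25\,650$. The fibration has no section, so each stable map consists of one of our curves with nodal fibres attached. Unramified maps from chains are rigid and count once. The remaining maps have degree two over the normalisation of a nodal fibre attached to $E$, and they contribute zero by the local computation in \cite[\S5]{BL}. A chain of two fibres through a node can be attached at a given point in two ways. Hence
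\[324=\nu_1+48,\qquad25\,650=\nu_2+48\nu_1+\tbinom{48}2+2\cdot48,\]
and $\nu_2=11\,178$.

\subsection{Height $5$}
The complete system $|\ko_C(5)|=\{a-cx\}$ is a $g^7_{15}$. Let $W\subset|\ko_C(5)|\times C^{(7)}$ be the scheme of pairs $(s,D)$ with $s|_{2D}=0$. It is the zero scheme of a section of a bundle $\mathcal B$ of rank $14$. By de Jonqui\`eres' formula \cite[VIII.5]{ACGH}, $c_{14}(\mathcal B)$ is $2^7$ times the coefficient of $z^7$ in $(1+2z)^{10}(1+z)^{-2}$, which is $394\,752$.

The solutions of $a^3+Aac^2+Bc^3=(t-p)b^2$ with $c=t-q$ and $a(q)\ne0$ form a smooth irreducible family of dimension $22$. So they are reduced points of $W$, and $db$ has simple zeros, none of which is a cusp. These are the sections counted by $N_5$, and they give immersions.

If $c\ne0$ divides $a$, then $c$ must vanish at a cusp. Moreover $a/c$ then defines either a section of $S$, or a section of height $4$ of a twist with $p$ at that cusp. The first does not exist. The second is a special member of an irreducible family of dimension $22$, so it does not exist either.

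If $c=0$, then $a$ is $t-t_i$ times a square. Writing $\varpi^*t_i=2P_i+P_i'$, this gives $24$ planes $|\mathcal L|\subset W$ with $\mathcal L=\ko_C(2)(P_i)$. We show that each contributes $4$.

Let $P_\tau$ be the point near $P_i'$ with coordinate $t-t_i=\tau$. Near $|\mathcal L|$, the scheme $W$ parametrises the divisors of the square roots of $\ko_C(5)(-P_\tau)$. These bundles arise from $\mathcal L$ by regluing around $P_i'$ with $(1-\tau/(t-t_i))^{1/2}$. The sections of $\mathcal L$ vanish at $P_i'$ to orders $0,1,2$, and those of $K_C\otimes\mathcal L^{-1}$ to orders $0,\dots,4$. So the cohomology is computed by a $5\times3$ matrix with leading terms $\binom{1/2}{i+j+1}(-\tau)^{i+j+1}$. Up to scaling this is the Hankel matrix of the Catalan numbers, whose principal minors are non-zero. The elementary divisors are therefore $\tau,\tau^3,\tau^5$, and locally
\[W\cong\{\tau b_0=\tau^3b_1=\tau^5b_2=0\}\subset\IP^2\times\IC .\]

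Let $\eta$ be the class of a line. The exceptional divisor of the blow-up of this ideal lies in $\IP^2\times\IP^2$ and has class $\eta-\eta'$. Its components are $\IP^2\times\mathrm{pt}$, $\IP^1\times\IP^1$ and $\mathrm{pt}\times\IP^2$, with multiplicities $1,3,5$. So the Segre class is
\[(1-\eta+\eta^2)+3(\eta-2\eta^2)+5\eta^2=1+2\eta.\]

On $|\mathcal L|$ the hyperplane class of $|\ko_C(5)|$ restricts to $2\eta$. We have $h^1(\mathcal L)=5$ and $h^1(\ko_C(5))=2$. Hence the restriction sequences to $D$ and $2D$ show that $\mathcal B$ minus the normal bundle of the plane has total Chern class $(1+\eta)^5(1+2\eta)^{-2}=1+\eta+2\eta^2$. By \cite[4.2.6 and 6.1]{Fu} the plane contributes $2+2=4$. Thus $N_5=394\,752-96$, and Proposition \ref{prop:N} is proved.

\section{The fibre of the period map}

\subsection{Classification of the points of $\kz$}

\begin{thm}\label{thm:Z}
The scheme $\kz$ is finite, and its points are those of Table \ref{tab:Z}. Here $N$ is the number of points of $\Phi^{-1}(S)$, and lengths are measured in orbifold charts.
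\end{thm}

\begin{table}[ht]
\caption{The points of $\kz$}\label{tab:Z}
\begin{tabular}{clccr}\toprule
Type&description&orbifold number&length&contribution\\\midrule
$P$&$p\ne q$, $\ke$ trivial&$2N$&$1$&$2N$\\
$D$&all points of type $\ty{III}d$&$\frac{24}{36}(3^{20}-3^{10})$&$28$&$65\,085\,539\,904$\\
$S(14)$&section of height $14$&$2N_{14}$&$1$&$11\,709\,536\,256$\\
$S(8)$&section of height $8$&$2N_8$&$15$&$377\,855\,280$\\
$S(5)$&section of height $5$&$2N_5$&$20$&$15\,786\,240$\\
$F(2)$&rational flex, twice $\ty Ib$&$\frac12\cdot24\cdot23$&$63$&$17\,388$\\
$F(1)$&rational flex, $\ty{III}b$&$24$&$104$&$2\,496$\\\bottomrule
\end{tabular}
\end{table}

Subtracting the last six contributions from the number in Proposition \ref{prop:class} gives $2N=91\,491\,711\,840$. In particular $\Phi$ is dominant, so $\Phi=\mathcal P$ by Proposition \ref{prop:period}. This proves the theorem of the introduction.

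We first find the points of $\kz$, and then compute the lengths case by case.

\subsection{First observations}
Words such as \emph{rational point} and \emph{rational flex} refer to the smooth cubic $\phi=0$ over $\IC(t)$.

\begin{lem}\label{lem:flex}
The points of $\Sigma$ with a rational flex are the following. There is one over each $(t_i,t_j)$ with $i\neq j$; both its collisions have type $\ty Ib$, and its stabiliser has order two. There is one smooth point of type $\ty{III}b$ over each $(t_i,t_i)$.
\end{lem}
\begin{proof}
Suppose that the monodromy fixes a flex $o$. Then the product of each cluster is a scalar multiple of the product of the corresponding reflections fixing $o$. Comparing traces, we see that $\ty{II}b$ and $\ty{III}e$ cannot occur. We also see that the scalar is $\zeta$ in types $\ty Ib$ and $\ty{III}d$, is $\zeta^{-1}$ in type $\ty{III}b$, and is $1$ otherwise. The scalars must multiply to $\zeta^{-1}$, which leaves the two stated cases.

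Fix $o$. For $\ty Ib$, the side $L\not\ni o$ determines $o_p$. This gives $2\cdot2$ tuples, on a chart of degree $4$ preserved by $r_o$. For $\ty{III}b$, the side $L\not\ni o$ and $o_p\in L$ determine $o_q$. This gives $6$ tuples, on two charts of degree $3$ exchanged by $r_o$.
\end{proof}

Now consider a point of $\kz$ without a rational flex. Write $\ke=\bigoplus\ko(n_i)e_i$ with $n_1\ge n_2\ge n_3$, and let $O=(0:0:1)$. The coefficient of $e_1^ie_2^je_3^k$ in $\phi$ has degree $3+in_1+jn_2+kn_3$. We count dimensions as the number of parameters of $\phi$, plus that of $p,q$, minus the dimension of the relevant group of automorphisms of $\ke$ of determinant one. This is legitimate because a smooth cubic has finite stabiliser.

\begin{lem}\label{lem:off}
If $p\neq q$, then the point lies in one of four irreducible families of dimension $22$. Up to exchanging $p$ and $q$, they are:
\[\begin{array}{cccc}
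&(n_1,n_2,n_3)&(m_p,m_q)&\text{splitting type of }\kf\\
P&(0,0,0)&(e_1,e_1)&(0,-2,-2)\\
S(14)&(1,0,-1)&(e_2,e_2)&(0,-1,-3)\\
S(8)&(1,1,-2)&(e_1,e_1)&(1,-1,-4)\\
S(5)&(2,0,-2)&(e_3,e_1)&(1,-2,-3)
\end{array}\]
\end{lem}
\begin{proof}
By continuity, $\phi(p)=m_p\ell_p^2$ also holds when $p$ is a cusp. Trivial $\ke$ gives the family $P$, of dimension $28+2-8$.

Let $\ke$ have type $(1,0,-1)$. A section $le_1+ce_2$ of $\kf$ is non-zero at $p$ or at $q$, so the constant $\phi(O)$ vanishes. If $c\neq0$, we may assume that the section is $e_2$. This gives $S(14)$, of dimension $27+2-7$. If $c=0$, then one of $m_p,m_q$ is $e_1$, and the dimension is at most $28+2-9=21$.

For type $(2,-1,-1)$, the restriction of $\phi$ to $e_1=0$ is a constant binary cubic with a double root. It is not a cube, since there is no rational flex. The dimension is $31+2-12=21$.

Let $n_3\le-2$. Then $O$ lies on the cubic. It is not a flex, so $n_2\ge0$. It is a smooth point, so $n_3\geq n_2-3$. Whenever the coefficient of $e_3^2$ is non-zero at $p$, it is proportional to $m_p$. Three types remain.

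For $(3,0,-3)$ we get $m_p=e_1$. So the constant coefficient of $e_2^2e_3$ vanishes and $O$ is a flex, which is excluded. For $(1,1,-2)$ the coefficient of $e_3^2$ is constant, and we get $S(8)$, of dimension $32+2-12$. For $(2,0,-2)$ the coefficients of $e_1e_3^2$ and $e_2^2e_3$ are non-zero linear forms, and one of them vanishes at each of $p$ and $q$. This gives $S(5)$, of dimension $33+2-13$.
\end{proof}

\begin{lem}\label{lem:diag}
If $p=q$, then the point has type $\ty{III}d$. At every point of this type $\ke$ is trivial.
\end{lem}
\begin{proof}
The Jacobian is $S$, so a rational point would be a flex. Hence either $\ke$ is trivial, or it has type $(1,0,-1)$ and the constant $\phi(O)$ is non-zero. In type $\ty{III}d$ the exponents give $\phi=t(\epsilon_1^3+\epsilon_2^3+t\epsilon_3^3-3\epsilon_1\epsilon_2\epsilon_3)$. So $\phi(p)=0$, and $\ke$ is trivial.

In types $\ty{II}a$ and $\ty{III}a$ we have $\phi\equiv m_p\epsilon_2^2$ modulo $d$, up to a unit, and a section of $\kf$ is a multiple of $m_p$ modulo $d$. For type $(1,0,-1)$ this forces $\phi(O)=0$, as before. For trivial $\ke$ we get a special member of the closure of the family $P$, so the dimension is at most $21$.

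The remaining points lie on $\Lambda$. Give $t-p$, $m_p$, $m'$ and a third basis vector the weights $3,2,1,0$. In type $\ty{II}b$ the exponents show that $\phi$ has only terms of weight at least $6$. By continuity this also holds in types $\ty{III}b$, $\ty{III}c$ and $\ty{III}e$.

By \eqref{eq:K}, a section of $\kf$ is $t-p$ times a section of $\ke(-1)$ whose value at $p$ lies in $\langle m_p,m'\rangle$. So $\ke$ has type $(1,0,-1)$. Since $\phi(p)$ is a multiple of $m_p^3$ and $\phi(O)\ne0$, we may assume $m_p=e_3$ and $m'=e_1$. The weights impose $13$ independent conditions on $\phi$, and the dimension is $27+1-7=21$.
\end{proof}

\subsection{Types $P$ and $D$}
The family $P$ is smooth at its general member, which lies in $\Sigma^\circ$. By generic smoothness its points on $S$ are reduced. By Section \ref{s:K3}, and because $S$ admits no automorphism of the base, they correspond to the points of $\Phi^{-1}(S)$ together with an ordering of $\{p,q\}$.

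At a point of type $\ty{III}d$ the bundle $\ke$ is trivial. So $\kz$ is defined by the map from $\kk$ to $(\ke/d\ke)/H^0(\ke)$. By \eqref{eq:K}, its columns have leading terms $(x^4+2xy^3,y^4+2x^3y,3x^2y^2)$ and $(y^2,x^2,0)$. These are independent outside the origin, so the length is $28$ by Lemma \ref{lem:weights}. The chart has degree $36$ over $\IP^1\times\IP^1$, and Table \ref{tab:types} gives the number of points.

\subsection{Types $S(14)$, $S(8)$ and $S(5)$}
For a point of $\Sigma^\circ$, let $Y$ be the minimal resolution of $\{\phi=0\}$. Let $L$ be $\ko(1)$ minus the two fibre components $m_p=0$ and $m_q=0$. Then $L$ has degree $3$ on these components and degree $0$ on the other components of the two fibres. Its direct image is $\kf$, and $\chi(L)=-1$, that is, $L^2=-5$.

Let $O$ be a section which misses $j$ of these two components. Then $L-3O$ defines a section $P$ of $S_{p,q}$ with the same $j$, of height
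\begin{equation}\label{eq:height}
-(L-3O)^2-9j=32+6L\cdot O-9j .
\end{equation}
In the three families $(L\cdot O,j)$ is $(-3,0)$, $(-4,0)$ and $(-3,1)$. So the heights are $14$, $8$ and $5$.

Conversely, let $P$ be one of the sections of Proposition \ref{prop:N}. By \eqref{eq:height} we can add a vertical divisor to $2O+P$ to obtain a class $L$ with $L^2=-5$ and with the above degrees. This defines a point of $\Sigma^\circ$. As $\kf$ has a quotient of degree at most $-3$, the point lies in $\kz$. The quotient of $\ke$ given by $O$, together with $j$, singles out the corresponding row of Lemma \ref{lem:off}. So the general members of the three families lie in $\Sigma^\circ$, and the numbers of points are $2N_{14}$, $2N_8$ and $2N_5$.

To compute the lengths, cover $\IP^1$ by an inner disc around a point $t=0$ and an outer disc. The section $O$ deforms over each of them. On the overlap the two deformations differ by a translation $z\mapsto z+v(t)$, where $z$ is the elliptic logarithm centred at $O$. We can normalise $v$ to have two terms, representing its class in $H^1(N_O)=H^1(\ko(-3))$.

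The two coefficients of $v$ are coordinates on $\Sigma$. Indeed, if they vanish along a tangent vector, then $P$ deforms to first order, and so does the map $\{s^2=d\}\to S$. An immersed rational curve on a K3 surface is rigid, so $p$ and $q$ do not move.

\subsubsection{Type $S(14)$}
Here $H^1(\kf)=H^1(L|_O)$, and the first order obstruction to deforming the section $e_2$ is $v\,\partial_ze_2$. For a general member of the family, $e_2$ is not the tangent at $O$. So $\partial_ze_2$ trivialises $L|_O\otimes N_O^{-1}$, and the length is $1$.

\medskip
In the other two cases $\kf$ splits in a basis vanishing to orders $2,1,0$ along $O$, with decreasing degrees. Deform it to a basis with the same vanishing orders over the outer disc. On the overlap, any other deformation with these orders differs from it by a triangular matrix. This matrix is the product of an automorphism over the outer disc and a matrix regular at $t=0$, whose off-diagonal entries vanish to order greater than the difference of the degrees. The second factor only contributes terms of higher weight below. So we may test whether a section extends over the outer disc by the growth of its Taylor coefficients at $z=0$. We write $(\ )_+$ for the polynomial part of a Laurent series.

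\subsubsection{Type $S(8)$}
Let $t=0$ be the point where $P$ meets $O$, and write $v=u_1t^{-1}+u_2t^{-2}$. Give $t,z,u_1,u_2$ the weights $1,1,2,3$. After scaling, a flex passes through this point along $z=-t$. Put $w=t+v$. To leading order the inner sections are
\[\sigma=s_1(t)(z+w)^3+s_2(t)(z+w)+s_3(t).\]
The outer conditions are $s_1=O(t)$, $\partial_z\sigma(0)=O(t^{-1})$ and $\sigma(0)=O(t^{-4})$. They determine $s_2$ and $s_3$. What remains is the vanishing of the coefficients of $t^{-1},t^{-2},t^{-3}$ in $s_1w^3-3w(s_1w^2)_+$. For $s_1=1$ and $s_1=t$ these coefficients form the matrix
\[\begin{pmatrix}-3u_1^2&-6u_1u_2\\0&u_1^3-3u_2^2\\u_1^3+3u_2^2&3u_1^2u_2\end{pmatrix},\]
which has rank two outside the origin. Lemma \ref{lem:weights} with $\alpha=(4,5,6)$ and $\beta=(0,1)$ gives the length $90/6=15$.

\subsubsection{Type $S(5)$}
Let $t=0$ be the point $p$, and write $v=u_1t^{-1/2}+u_2t^{-3/2}$. Give $t,z,u_1,u_2$ the weights $2,0,1,3$. On the smooth fibre of the double cover, $O$ differs from the fixed flex by a point of order two. Let $\psi=z^2+\alpha z^4+\beta z^6+\gamma z^8+\cdots$ be the elliptic function with a double pole at that flex. It satisfies $\psi'^2=4\psi(1+3\alpha\psi+\delta\psi^2)$, where
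\[5\beta=2\alpha^2+\delta,\qquad7\gamma=9\alpha\beta-3\alpha^3,\qquad\delta(4\delta-9\alpha^2)\neq0 .\]
The outer conditions are $\partial_z^2\sigma(0)=O(t^2)$, $\partial_z\sigma(0)=O(t^{-1/2})$ and $\sigma(0)=O(t^{-3})$. To leading order they force an inner section to have the form
\[\sigma=(s_0+s_1t)\,t\,\psi(z+v)-s_1u_1t^{3/2}\psi'(z+v)+s_3(t).\]
Three equations in $s_0,s_1$ remain. The coefficient of $t^{1/2}$ in $\partial_z\sigma(0)$ gives $s_0u_1+s_1(u_2-4\alpha u_1^3)=0$. The other two are the coefficients of $t^{-1}$ and $t^{-2}$ in $\sigma(0)$.

If $u_1=0\ne u_2$, the first equation gives $s_1=0$ and the last gives $s_0=0$. If $u_1=1$, a non-zero solution has $s_1=1$ after scaling. The last two equations then become
\[u_2^2+\alpha u_2-2\alpha^2+\delta=0,\qquad(u_2-\alpha)(2u_2+\alpha)^2=0,\]
the second after reduction modulo the first. A common root would force $\delta=0$ or $4\delta=9\alpha^2$. So Lemma \ref{lem:weights} applies with row weights $(1,4,6)$ and column weights $(0,2)$, and the length is $60/3=20$.

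\subsection{Types $F(2)$ and $F(1)$}
Away from the collisions the cubic is now the Weierstrass model. A section of $\ke$ is given there by the coordinates $\xi_1,\xi_2,\xi_3$ of \eqref{eq:weier}, which are sections of $\ko(3)$, $\ko(-1)$ and $\ko(-2)$.

We will need the equations to first order in $t$ beyond their leading terms. To this order $S$ enters only through two \emph{jet parameters} at the cusp: the logarithmic derivative of $\mu_1$, and the second derivative of $\kappa^3$ with respect to an affine coordinate. They enter linearly and vary freely with $S$. So an expression of this order which is non-zero when both parameters vanish is non-zero for our $S$. We therefore compute with $\mu_1=1$, treating $t=\kappa^3$ as an affine coordinate.

\subsubsection{Type $F(2)$}
Let the two cusps be $0$ and $\infty$, with chart coordinates $x$ and $y$. Multiplying the frame $\ty Ib$ by $t^{-1/3}$ makes its monodromy that of the Weierstrass model. Put $T=w^2=p-t$ and $\beta=(1+x/w)^{2/3}(1-x/w)^{1/3}$. The sections of $\kf$ near $0$ are given by holomorphic functions $g(T)$ and $f(w)$, with
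\begin{equation}\label{eq:F2}
\sigma_1(w)=\sigma_2(-w)=-\frac f{w\beta},\qquad xg(0)-f(0)=0,\qquad g(0)-3f'(0)=0 .
\end{equation}
For $y=0$ the conditions at $\infty$ say that $\xi_1,\xi_2,\xi_3$ are $O(t^2),O(t^{-1}),O(t^{-3})$, after adding a multiple of $t^4\xi_2$ to $\xi_1$. We give $w,x,y$ the weights $1,1,3$.

To see the effect of $y$, assign the levels $2n$, $2n$, $2n-1$ to the coefficients of $t^{3-n}$, $t^{-1-n}$, $t^{-2-n}$ in $\xi_1,\xi_2,\xi_3$ respectively. Consider a coefficient of level $k$ which has to vanish for $y=0$. By the homogeneity of the model at $\infty$, it must now equal a combination of the free coefficients, in which one of level $k'$ is multiplied by $O(y^{k'-k})$. In our grading, such a contribution of $\xi_i$ to $\xi_j$ has relative weight at least $4(k'-k)-c_i+c_j$, where $c=(6,-2,-6)$. This is at least $8$, with two exceptions of relative weight $0$. Both occur in the equation for the coefficient of $t^{-2}$ in $\xi_3$.

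So to leading order $g=g_0+g_1T+g_2T^2$ and $f=-(wg\beta)_+$. Four equations remain: the two in \eqref{eq:F2}, and those for the coefficients of $t^{-1}$ and $t^{-2}$ in $\xi_3$. Put $x=3$ and $\beta=\sum b_kw^{-k}$, so that $(k+1)b_{k+1}=b_k+9(k-2)b_{k-1}$. On $g=T^n$ the first three equations take the values $b_{2n+1}+3\delta_{n0}$, $3b_{2n}+\delta_{n0}$ and, up to a constant factor, $b_{2n+3}-b_{2n+2}$. For $n=0,\dots,3$ this is the matrix
\[\begin{pmatrix}4&-4/3&-20/3&-364/9\\4&-12&-28&-388/3\\8/3&8/3&8/3&-1832/81\end{pmatrix}.\]
The combination $(-1,\frac13,1)$ of the rows is $(0,0,0,-\frac{2048}{81})$. So the determinant of the first three equations in $g_0,g_1,g_2$ vanishes in its leading weight $10$. The factor $1-t$ in $\xi_1$ adds $-g_2T^3$ to $g$. Hence the initial form of the determinant is a non-zero multiple of $x^{12}$.

Eliminate $g_0$ with the second equation. In the resulting $3\times2$ matrix the first entry starts with a non-zero multiple of $x^3$. By the symmetry between the two cusps, the last entry, which has weight $9$, contains $y^3$. In the ordinary grading all entries have order at least three, and the cubic part has rank two for $xy\neq0$.

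We apply Lemma \ref{lem:weights}\,(ii), with $\nu=27$. In the chart $y=xy'$ the first entry becomes a unit, and two equations of weight $6$ remain, where $y'$ has weight $2$. Their initial forms are $x^6$ and a form containing $y'^3$, so they have length $18$. The same holds at the other axis. The total length is $27+2\cdot18=63$.

\subsubsection{Type $F(1)$}
Everything depends only on $\eta=x^2$ and $s=y/3$. So it suffices to show that the length in $(\eta,s)$ is $52$. Put $T=t-3s$, so that $d=T^2-4\eta^3$. By \eqref{eq:K} the local sections of $\kf$ are
\[(Ta+4\eta^2b)\,\epsilon_1+(\eta a+Tb)(\epsilon_2+3\eta\epsilon_3)+dc\,\epsilon_3\]
with $a,b,c$ holomorphic in $T$. Multiply by $t^{-2/3}$ and renumber the sheets to match \eqref{eq:weier}. Give $T,\eta,s$ weight one, and put $\rho=(1+3s/T)^{1/3}$ and $k=2\eta a+Tb$. We have $u^{1/3}=T^{1/3}(1-\eta^3/3T^2+\cdots)$ and $u^{1/3}v^{1/3}=\eta$. Up to terms of relative weight two,
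\begin{align*}
\rho g&=Ta+\bigl[5\eta^2b+\tfrac23\eta^3a/T\bigr],\\
\rho^2\sigma_2&=k+\bigl[\tfrac{10}3\eta^3b/T-\tfrac13\eta^4a/T^2\bigr],\\
t\sigma_1&=3\eta(k-\eta a)+T^2c-\bigl[4\eta^3c\bigr],
\end{align*}
where the brackets have relative weight one. The outer conditions are
\[(1-t)g=O(T^3),\qquad\sigma_2-g=O(T^{-1}),\qquad t\sigma_2-t\sigma_1=O(T^{-2}).\]

To leading order $a=a_0+a_1T+a_2T^2$ and $k=(T\rho a)_+$, and $c$ is determined. Four equations remain. The first is $k(0)=2\eta a(0)$, and the others are the coefficients of $T$, $1$ and $T^{-1}$ in $t\sigma_2-t\sigma_1$. Add $3\eta$ times the first equation to the third, and multiply the last by $\frac32$. The leading matrix is then
\[\begin{pmatrix}s-2\eta&-s^2&\frac53s^3\\2s-3\eta&3\eta^2-3\eta s-s^2&3\eta s^2+\frac43s^3\\-3\eta^2&-\frac13s^3&s^4\\s^3&-s^4&s^5\end{pmatrix}.\]
Its row weights are $(1,1,2,3)$ and its column weights are $(0,1,2)$, so $\nu=45$ in Lemma \ref{lem:weights}. For $s\ne0$, eliminating two unknowns with the first and last rows turns the third row into a unit times $(s-3\eta)^2$. So the matrix degenerates only for $s=3\eta$ and $s=0$. We blow up by substituting $\eta s,\eta T$ for $s,T$. This amounts to setting $\eta=1$ above and multiplying the brackets, and the $t$ in $1-t$, by $\eta$.

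\emph{The point $s=3$.} Here
\[\rho=1+3T^{-1}-9T^{-2}+45T^{-3}-270T^{-4}+1782T^{-5}-12474T^{-6}+\cdots.\]
The solution for $\eta=0$ is $a=(T+3)^2$, $b=T^2+7T+6$, $c=T^2+9T+12$. Along $\eta=0$, elimination with the first and last equations turns the other two into $(s-3)^2$ times a vector, which at $s=3$ is a non-zero multiple of $(4,-3)$.

To first order in $\eta$, the first and last equations are solved by
\[a=(T+3)^2+\eta\bigl(T^3-\tfrac{95}3T-88\bigr),\]
where the term $T^3$ comes from the factor $1-t$. The coefficient of $\eta$ in $\rho^2\sigma_2$ is then
\[T^4+3T^3-\tfrac{107}3T^2-\tfrac{262}3T-153+18T^{-1}-3T^{-2},\]
and the other two equations take the values $(-16,24)\eta$. This vector is independent of $(4,-3)$. So the ideal is $(\eta,(s-3)^2)$, of length $2$.

\emph{The point $s=0$.} Normalise $a_2=1$ and eliminate with the first two equations. For $\eta=0$ we get $a_0=\frac56s^3+O(s^4)$, while $a_1$ and $b(0)$ are $O(s^2)$. At $s=0$ we have $b=T^2-2T$ and $c=T^2-3T+3$. The first order correction of $a_0$ there is $\frac72\eta$, so the third equation takes the value $(-\frac{21}2+12)\eta$.

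In the last equation, the coefficient of $\eta$ is a multiple of $\psi_{-2}+s\psi_{-1}-s^2\psi_0+O(s^3)$, where $\sum\psi_iT^i$ is the coefficient of $\eta$ in $\rho^2\sigma_2$. By the estimates just given, $\psi_{-2}=O(s^3)$, $\psi_{-1}=O(s^2)$ and $\psi_0=O(s)$. The two remaining equations are therefore
\[\tfrac32\eta-\tfrac52s^3+O(s^4,\eta s,\eta^2),\qquad s^5+O(s^6,\eta s^3,\eta^2).\]
The jet parameters do not change these expansions. They add a multiple of $\eta T^3$ to $a$, and they alter the other outer conditions by $\eta$ times the leading coefficients of $\xi_2$ and $\xi_3$. All these changes contribute $O(\eta s^3)$. So the length is $5$.

The total is $45+2+5=52$, as required. This completes the proof of Theorem \ref{thm:Z}.

\end{document}
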